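# Classifying $C^*$-algebras with finitely many ideals by finitely many $K$-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite $T_0$ spaces $X$ for which the stable, separable, nuclear, $\mathcal O_\infty$-absorbing $C^*$-algebras with primitive ideal space $X$ and UCT subquotients can be classified by finitely many $K$-theoretic functors. This is possible precisely when a quadratic form attached to $X$ is positive definite, and then one functor for each positive root gives a universal coefficient theorem. We also exhibit spaces over which no finite invariant suffices even in real rank zero, or even when all finite coefficients are added.

## 1. Introduction

A representation of a quiver is built from simple pieces. Gabriel's theorem [Gb] says when finitely many numbers are enough to record how the pieces fit together: the quiver must be a Dynkin diagram. A $C^*$-algebra with finitely many ideals is also built from simple pieces, and we shall see that its classification obeys the same dichotomy.

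Eilers, Restorff and Ruiz [ERR] ask which algebraic invariants, if any, classify such an algebra when its simple subquotients are classifiable. Their theorem for algebras with both finite and infinite subquotients takes as input an invertible element of $KK(X)$, where $X$ is the primitive ideal space. So does Kirchberg's theorem [Ki, Ga] in the purely infinite case. One therefore needs an invariant whose isomorphisms lift to $KK(X)$.

Meyer and Nest [MN2] proved that filtered $K$-theory is such an invariant when the ideals are linearly ordered. They also showed that it fails over a space with four points, and that one extra $K$-group repairs it there. Bentmann and Köhler [BK] proved that filtered $K$-theory suffices exactly for disjoint unions of accordion spaces, and further four-point spaces were treated in [Be, ARR]. Meyer and Nest left open whether finitely many extra groups always suffice. To our knowledge this has not been settled even for spaces with four points.

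Order $X$ by letting $x\le y$ if every open set containing $x$ contains $y$. We call $X$ a **Dynkin space** if the quadratic form
$$q_X(v)=\sum_{x\le y}v_xv_y,\qquad v\in\mathbb Z^X,$$
is positive definite. By a *finite invariant* we mean any finite list of homology theories for $C^*$-algebras over $X$ with finitely generated coefficients, together with all natural transformations between them. Precise definitions are in Section 2.

**Theorem 1.1.** *For a finite $T_0$ space $X$ the following are equivalent.*

1. *$X$ is a Dynkin space.*
2. *Some finite invariant classifies all Kirchberg $X$-algebras.*
3. *Some finite invariant classifies the Kirchberg $X$-algebras whose subquotients have finite $K$-groups.*

*In this case the invariant can be chosen to satisfy a universal coefficient theorem and to consist of one functor for each positive root of $q_X$.*

For instance, consider the orders on four points given by
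$$a_1,a_2,a_3<b\qquad\text{and}\qquad a_1,a_2<b_1,b_2 .$$
The first has type $D_4$, and its twelve positive roots account for the eleven groups of filtered $K$-theory and the extra group of [MN2]. The second is the *pseudocircle*. Its form vanishes at $(1,1,-1,-1)$, so no finite enlargement of filtered $K$-theory is complete.

The proof draws on

- the triangulated category $KK(X)$ [MN1], and the idea from [MN2] of building counterexamples from products of two phantom maps;
- the reflection functors of Bernstein, Gelfand and Ponomarev [BGP], and Tits' dimension count;
- the use of generic members of a family to produce phantom maps, which is familiar from lower bounds for dimensions of derived categories [Ro, Op].

The key technical result, Theorem 3.6, replaces the order on $X$ by a quiver without relations. It is an integral, $KK$-theoretic counterpart of results on algebras with positive Euler form [AS]. For a general account of finite test categories and universal coefficient theorems, see [DSS].

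Filtered ordered $K$-theory classifies unital graph algebras [ERRS], and in real rank zero it survives over some spaces where it fails in general [ARR]. One might therefore hope that real rank zero removes the obstruction, or that coefficients do. Section 6 refutes both hopes, using spaces with ten and sixteen points. These negative results do not exclude secondary invariants, such as the obstruction classes of Bentmann and Meyer [BM].

## 2. Notation and conventions

### 2.1. $C^*$-algebras over topological spaces

Throughout, $X$ is a finite $T_0$ space and $U_x=\{y:y\ge x\}$. Closed sets are downward closed. A subset is connected exactly when its comparability graph is connected.

A **Kirchberg $X$-algebra** is a stable, separable, nuclear, $\mathcal O_\infty$-absorbing, tight $C^*$-algebra over $X$ whose simple subquotients are in the bootstrap class $\mathcal N$. We write $[A,B]_*=KK_*(X;A,B)$ and $[A,B]=[A,B]_0$. We use the following facts.

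**(F1)** [MN1] The category $KK(X)$ is triangulated, has countable direct sums, and its suspension satisfies $\Sigma^2\cong\mathrm{id}$. The functors $A\mapsto K_*(A(Y))$, for $Y$ locally closed, are homological. There are exterior products, exact in each variable on nuclear algebras.

**(F2)** [MN1] Let $R_x$ be $\mathbb C$ placed at $x$. Then $[R_x,A]_*\cong K_*(A(U_x))$. The localizing subcategory $\mathcal B(X)$ generated by the $R_x$ contains every separable nuclear algebra over $X$ whose fibres are in $\mathcal N$. Every object of $\mathcal B(X)$ is $KK(X)$-equivalent to a Kirchberg $X$-algebra.

**(F3)** [Ki, Ga] Every $KK(X)$-equivalence between Kirchberg $X$-algebras is induced by an isomorphism over $X$.

By (F2), $[R_x,R_y]_*$ is $\mathbb Z$ in degree zero if $x\le y$, and is zero otherwise. The canonical generators compose to generators.

We write $A/n=A\otimes\mathcal O_{n+1}$. This is a cone of $n\cdot\mathrm{id}_A$, and its identity is annihilated by $n^2$.

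An object $A\in\mathcal B(X)$ is **small** if all groups $[R_x,A]_*$ are finitely generated. Its *support* is the set of $x$ with $[R_x,A]_*\neq0$. For closed $W\subseteq X$, let $\mathcal S(W)$ be the triangulated subcategory generated by the $R_z$ with $z\in W$.

**Lemma 2.1.** *Let $A$ be small and $W$ closed. There is a morphism $A_W\to A$, with $A_W\in\mathcal S(W)$, which is bijective on $[R_z,-]_*$ for all $z\in W$. Consequently, $\mathcal S(W)$ consists of the small objects supported in $W$.*

*Proof.* List $W$ as $z_1,\dots,z_m$, with larger points first, and put $A_0=A$. A free resolution of the group $[R_{z_i},A_{i-1}]_*$ gives an object $G_i$, built from finitely many copies of $R_{z_i}$, and a morphism $G_i\to A_{i-1}$ which is bijective on $[R_{z_i},-]_*$. Let $A_i$ be its cone.

Since $[R_{z_k},G_i]_*=0$ for $k<i$, we get $[R_z,A_m]_*=0$ for all $z\in W$. Take for $A_W$ the fibre of $A\to A_m$. Objects of $\mathcal S(W)$ are supported in $W$. So if $A$ is supported in $W$, then $A_W\to A$ is bijective on every $[R_x,-]_*$, and hence invertible. ∎

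It follows that $[T,-]_*$ preserves direct sums when $T$ is small, and is finitely generated on small objects. The *Euler form*
$$\chi(A,B)=\operatorname{rank}[A,B]_0-\operatorname{rank}[A,B]_1$$
is unitriangular on the $R_z$. Hence their classes form a basis of the Grothendieck group of $\mathcal S(W)$, and in this basis $\chi(v,v)=q_W(v)$.

### 2.2. Finite invariants

**Definition 2.2.** An *invariant* is a family $\mathcal G$ of $\mathbb Z/2$-graded homological functors from $\mathcal B(X)$ to abelian groups. An isomorphism $\mathcal G(A)\cong\mathcal G(B)$ is a family of isomorphisms $G(A)\cong G(B)$, $G\in\mathcal G$, which commute with all natural transformations of either degree between members of $\mathcal G$.

The invariant is **finite** if $\mathcal G$ is finite and every $G(R_x)$ is finitely generated. It **classifies** a class of algebras if members with isomorphic invariants are isomorphic as $C^*$-algebras.

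Filtered $K$-theory is finite, and so are its refinements in [MN2, Be]. Positive cones add nothing for Kirchberg $X$-algebras, since every element of $K_0$ of a subquotient is positive.

Small objects $T_1,\dots,T_m$ define a finite invariant $([T_i,-]_*)_i$. By Yoneda's lemma it amounts to the graded module $F_T(A)=[T,A]_*$ over the ring $[T,T]_*$, where $T=\bigoplus T_i$.

## 3. Frames and reflections

Let $Q$ be a finite quiver without oriented cycles.

**Definition 3.1.** A **$Q$-frame** $P$ consists of small objects $P_v$, one for each vertex, and morphisms $P_\alpha\in[P_v,P_w]$, one for each arrow $\alpha\colon v\to w$. We require $[P_v,P_w]_*$ to be the free abelian group, in degree zero, on the composites along the paths from $v$ to $w$.

Let $\mathcal S(P)$ and $\langle P\rangle$ be the triangulated and localizing subcategories generated by $P$. A *module* $M$ consists of graded groups $M_v$ and degree zero maps $M_\alpha\colon M_w\to M_v$. It is a *lattice* if all $M_v$ are countable and free abelian. Every object $A$ gives a module $H(A)$ with $H_v(A)=[P_v,A]_*$, and $H$ detects isomorphisms in $\langle P\rangle$.

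For a countable free graded group $G$, let $P_v\otimes G$ be the corresponding sum of copies of $P_v$ and $\Sigma P_v$. Given a lattice $M$, let $\widehat M$ be the cone of
$$a_M\colon\bigoplus_{\alpha\colon v\to w}P_v\otimes M_w\longrightarrow\bigoplus_vP_v\otimes M_v ,$$
whose components are $P_\alpha\otimes1$ and $-1\otimes M_\alpha$. The map $H(a_M)$ is the standard projective resolution of $M$, so $H(\widehat M)=M$. For any $B$, composition with $a_M$ is the map
$$\delta\colon\bigoplus_v\operatorname{Hom}(M_v,H_v(B))\to\bigoplus_{\alpha\colon v\to w}\operatorname{Hom}(M_w,H_v(B)),\qquad \delta(f)_\alpha=H_\alpha(B)f_w-f_vM_\alpha. \tag{3.1}$$
Thus every module map $M\to H(B)$ is induced by a morphism $\widehat M\to B$. In particular:

**(3.2)** If $A\in\langle P\rangle$ and $H(A)$ is a lattice, then $A\cong\widehat{H(A)}$, and every module map $H(A)\to H(B)$ is induced by a morphism $A\to B$.

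The objects $\widehat M$, for $M$ even of total rank one, give a basis of the Grothendieck group of $\mathcal S(P)$. By (3.1), the Euler form in this basis is the Tits form $\sum_v d_v^2-\sum_{v\to w}d_vd_w$. It is positive definite exactly when $Q$ is **Dynkin**, that is, a disjoint union of diagrams of types $A$, $D$, $E$.

Let $v$ be a source of $Q$, and let $Q'$ be obtained by reversing the arrows at $v$. For a module $M$, consider the map
$$\theta\colon\bigoplus_{v\to w}M_w\to M_v .$$
The *reflection* of $M$ replaces $M_v$ by $\ker\theta$. We recall three facts from [BGP] about finite-dimensional modules over a field.

- An indecomposable $Q$-module is either the simple module at $v$, or has $\theta$ surjective and an indecomposable reflection.
- Dually, an indecomposable $Q'$-module is either simple at $v$, or has $M_v\to\bigoplus M_w$ injective. In the latter case, passing to the cokernel gives an indecomposable $Q$-module and inverts the reflection.
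- If $Q$ is Dynkin, dimension vectors put the indecomposables in bijection with the positive roots. There is a finite sequence of reflections at successive sources, independent of the field, whose composite annihilates every module. We call it a *terminating sequence*.

**Lemma 3.2.** *Let $v$ be a source, and form a triangle $P_v\to\bigoplus_{v\to w}P_w\to P_v'\to\Sigma P_v$. Replacing $P_v$ by $P'_v$ gives a $Q'$-frame $P'$ with $\mathcal S(P')=\mathcal S(P)$. For every $A$, the group $[P'_v,A]_*$ is an extension of $\ker\theta$ by the shifted $\operatorname{coker}\theta$, where $\theta$ is formed for $H(A)$.*

*Proof.* Let $u\ne v$. Since $[P_u,P_v]_*=0$, we have $[P_u,P'_v]_*=\bigoplus_{v\to w}[P_u,P_w]_*$, which has the required basis of paths. The map $\bigoplus_{v\to w}[P_w,P_u]_*\to[P_v,P_u]_*$ is bijective, so $[P'_v,P_u]_*=0$. Hence
$$[P'_v,P'_v]_*\cong[P'_v,\Sigma P_v]_*\cong[\Sigma P_v,\Sigma P_v]_*=\mathbb Z .$$
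The other claims follow from the triangle. ∎

**Definition 3.3.** An object $E\in\mathcal S(P)$ is a **root** if $H(E)$ is a lattice and $H(E)/p$ is an indecomposable module over $\mathbb F_p$ for every prime $p$.

Each member of a frame is a root, since its module is an indecomposable projective modulo every prime.

**Lemma 3.4.** *The frames $P$ and $P'$ have the same roots. If $Q$ is Dynkin, then:*

1. *every root is, up to suspension, a member of one of the frames along a terminating sequence;*
2. *up to isomorphism and suspension, roots correspond bijectively to the positive roots of $Q$;*
3. *for roots $E$ and $E'$, the group $[E,E']_*$ is free abelian, and $[E,E]_*=\mathbb Z$.*

*Proof.* Let $E$ be a root for $P$. If $H(E)$ is $\mathbb Z$ at $v$ and zero elsewhere, then so is the module of $E$ for $P'$, in the opposite degree. Otherwise $\theta$ is surjective modulo every prime, hence split surjective. The module of $E$ for $P'$ is then a lattice, and it reduces modulo $p$ to the reflection of $H(E)/p$. So $E$ is a root for $P'$. The converse is the dual argument: a map of finitely generated free groups which is injective modulo every prime is split injective.

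Now follow a root $E$ along a terminating sequence. At some step its module must be $\mathbb Z$ at the source $v$ and zero elsewhere. At that step a morphism $P_v\to E$ or $\Sigma P_v\to E$ is bijective on $H$, which proves (1).

The step at which this happens depends only on the rank vector of $H(E)$, so this vector determines $E$ up to suspension. Conversely, every indecomposable over $\mathbb F_2$ becomes simple at the source at some step. The corresponding frame member is a root with the same rank vector. This proves (2).

Finally, $E$ is up to suspension a member of a frame for which $E'$ is a root. This gives (3). ∎

**Proposition 3.5.** *Let $Q$ be Dynkin and $A\in\langle P\rangle$. If $[E,A]_*$ is free abelian for every root $E$, then $A$ is a direct sum of roots.*

*Proof.* Let $v$ be the first source of a terminating sequence. By Lemma 3.2, $G=\operatorname{coker}\theta$ embeds in $[P'_v,A]_*$, so it is free. The module $H(P_v\otimes G)$ is $G$ at $v$ and zero elsewhere. By (3.2), the quotient map from $H(A)$ onto this module is induced by a morphism $A\to P_v\otimes G$. A section $G\to H_v(A)$ gives a right inverse. Thus
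$$A\cong(P_v\otimes G)\oplus A_1,$$
and $\theta$ is surjective for $A_1$.

The summand $A_1$ inherits the hypothesis. Repeat the argument with $A_1$ and $P'$, and continue through the sequence. We obtain $A\cong(\text{a sum of roots})\oplus A_N$, where the map $\theta$ for $A_N$ is surjective at every step.

The module of $A_N$ for the last frame is therefore the iterated reflection of $H(A_N)$. Reflections commute with $-\otimes\mathbb Q$ and with directed unions, and every rational module is a directed union of finite-dimensional ones. So this last module vanishes rationally. It is a lattice, hence zero, and $A_N=0$. ∎

We now come to the key technical result.

**Theorem 3.6.**

1. *If $X$ is a Dynkin space, there is a frame $P$ with Dynkin quiver such that $\mathcal S(P)=\mathcal S(X)$ and every $R_x$ is a root.*
2. *If $X$ is not a Dynkin space, then $\mathcal B(X)$ contains a frame whose quiver is not Dynkin.*

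*Proof.* Call a small object $N$ *constant* on a closed set $Y$ if

- its support is $Y$,
- $[R_z,N]_*$ is $\mathbb Z$ in degree zero for $z\in Y$, and
- the maps $[R_{z'},N]\to[R_z,N]$ are bijective for $z\le z'$ in $Y$.

For example, $R_x$ is constant on the closure of $x$. The subcategories $\mathcal S(Y_i)$ belonging to the components $Y_i$ of $Y$ are mutually orthogonal. So by Lemma 2.1, $N$ is a direct sum of objects constant on the $Y_i$.

We prove the following by induction on the closed set $W$. The case $W=\emptyset$ is trivial.

> If $q_W$ is positive definite, then for each component $V$ of $W$ the category $\mathcal S(V)$ is generated by a frame on a Dynkin tree, and every object constant on a connected closed subset of $V$ is a root for that frame.

Let $W\neq\emptyset$ be closed and let $y$ be maximal in $W$. Suppose only that the form of $W'=W\setminus\{y\}$ is positive definite, so that the induction hypothesis applies to $W'$. Let $L_1,\dots,L_m$ be the components of $L=\{z:z<y\}$.

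*First case: two of the $L_i$ lie in the same component of $W'$.* Choose a shortest path in the comparability graph of $W'$ which joins two different $L_i$. It has no chords, it has length at least two, and its interior avoids $L$. Together with $y$ it forms a chordless cycle of length at least four.

By transitivity, the order relations alternate in direction around this cycle. The objects $R_z$ on the cycle therefore form a frame whose quiver is an alternating cycle, which is not Dynkin. Moreover, $q_W$ vanishes on the vector with alternating entries $\pm1$ along the cycle.

*Second case: the $L_i$ lie in distinct components $V_i$ of $W'$.* By Lemma 2.1 we have $(R_y)_{W'}=\bigoplus C_i$, with $C_i$ constant on $L_i$. By induction $C_i$ is a root. Using Lemma 3.4, we reflect and if necessary suspend the frame of $V_i$ so that $C_i$ is one of its members, say $P_{u_i}$.

Take the union of the frames of all components of $W'$. Adjoin $P_y=R_y$, with arrows $u_i\to y$ given by the morphisms $C_i\to R_y$. For every old vertex $u$,
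$$[P_u,R_y]_*=\bigoplus_i[P_u,P_{u_i}]_*,\qquad [R_y,P_u]_*=0 .$$
So we have a frame on a forest, and it generates $\mathcal S(W)$. Both $q_W$ and the Tits form of the forest represent the Euler form. Hence the forest is Dynkin exactly when $q_W$ is positive definite.

Let $N$ be constant on a connected closed set $Y\subseteq W$. If $y\notin Y$, then $H_y(N)=0$ and $N$ is a root by induction.

Suppose $y\in Y$. Every component of $Y\setminus\{y\}$ contains some $L_i$, and it contains only one since the $V_i$ are distinct. Thus $N_{W'}=\bigoplus N_i$, with $N_i$ constant on a connected closed set between $L_i$ and $V_i$. The module $H(N)$ equals $H(N_i)$ on the tree of $V_i$, equals $\mathbb Z$ at $y$, and vanishes elsewhere. By induction it is a lattice, and each $H(N_i)/p$ is indecomposable.

The arrow $u_i\to y$ sends a generator of $H_y(N)$ to the composite $C_i\to R_y\to N$. This composite is bijective on $[R_z,-]$ for $z\in L_i$, so it is not divisible by any prime $p$. In a direct sum decomposition of $H(N)/p$, the summand containing $H_y(N)/p$ therefore meets each $H(N_i)/p$, and so contains it. Thus $N$ is a root.

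If $q_W$ is positive definite, only the second case can occur, and the induction is complete. Taking $W=X$ gives (1). For (2), take a minimal closed set $W$ for which $q_W$ is not positive definite. Either case then produces a frame whose quiver is not Dynkin. ∎

## 4. Classification

In this section $X$ is a Dynkin space. Take the frame from Theorem 3.6. Let $T$ be the direct sum of its roots, one for each positive root of $q_X$, with the $R_x$ among the chosen representatives. Put $\Lambda=[T,T]_*$.

**Theorem 4.1.** *For $A,B\in\mathcal B(X)$ there is an exact sequence*
$$0\to\operatorname{Ext}^1_\Lambda(F_T(\Sigma A),F_T(B))\to KK(X;A,B)\to\operatorname{Hom}_\Lambda(F_T(A),F_T(B))\to0 .$$
*Every isomorphism $F_T(A)\cong F_T(B)$ lifts to a $KK(X)$-equivalence.*

*Proof.* Choose a countable sum $T_0$ of copies of $T$ and $\Sigma T$, and a morphism $T_0\to A$ which is surjective on $F_T$. Complete it to a triangle $T_1\to T_0\to A\to\Sigma T_1$. Then
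$$0\to F_T(T_1)\to F_T(T_0)\to F_T(A)\to0$$
is exact. The group $F_T(T_0)$ is free abelian by Lemma 3.4(3), so $F_T(T_1)$ is free abelian too. By Proposition 3.5, $T_1$ is a direct sum of roots.

Consequently the modules $F_T(T_i)$ are projective, and $[T_i,B]=\operatorname{Hom}_\Lambda(F_T(T_i),F_T(B))$. Applying $[-,B]_*$ to the triangle gives the exact sequence. A lift of an isomorphism is bijective on every $[R_x,-]_*$, so it is invertible. ∎

Together with (F3), this gives the implication (1)⇒(2) of Theorem 1.1 in a strong form.

**Corollary 4.2.** *Every isomorphism $F_T(A)\cong F_T(B)$ between the invariants of two Kirchberg $X$-algebras is induced by an isomorphism $A\cong B$ over $X$.*

Theorem 4.1 also supplies the lifting hypothesis in the theorem of [ERR] on algebras of mixed type.

**Corollary 4.3.** *Let $x$ be an open point of $X$. For $i=1,2$, let $A_i$ be a stable, separable, nuclear, tight $C^*$-algebra over $X$ with simple subquotients in $\mathcal N$. Suppose that $A_i(x)$ is AF, that $A_i/A_i(x)$ is $\mathcal O_\infty$-absorbing, and that the extension of $A_i/A_i(x)$ by $A_i(x)$ is full. If some isomorphism $F_T(A_1)\cong F_T(A_2)$ restricts to an order isomorphism of the groups $[R_x,A_i]=K_0(A_i(x))$, then $A_1\cong A_2$.*

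*Proof.* Lift the isomorphism by Theorem 4.1. The lift is an order isomorphism on the ideals by assumption, and on all subquotients of the purely infinite quotients automatically. Stable AF algebras have the corona factorization property. So [ERR, Theorem 4.6] applies with $U=\{x\}$. ∎

## 5. Phantom morphisms

A morphism $g$ is a **$\mathcal G$-phantom** if $G(g)=0$ for all $G\in\mathcal G$.

**Lemma 5.1.** *Let $\mathcal G$ be an invariant. Suppose that for infinitely many primes $p$ there are small objects $A_p$ and $B_p$, with identities annihilated by a power of $p$, and a nonzero morphism $\varphi_p\colon\Sigma^{-1}A_p\to B_p$ which is a product of two $\mathcal G$-phantoms.*

*Then for every $k$ there are $2^k$ pairwise non-isomorphic Kirchberg $X$-algebras whose subquotients have finite $K$-groups and whose invariants are isomorphic. Their common invariant is that of a finite direct sum of objects of the form $A_p$, $B_p$ and $R_x/q$.*

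*Proof.* Fix $p$ and drop it from the notation. Write $\varphi=g_2g_1$, with phantoms $g_1\colon\Sigma^{-1}A\to A'$ and $g_2\colon A'\to B$. Choose triangles
$$\Sigma^{-1}A\xrightarrow{g_1}A'\xrightarrow{j}C'\xrightarrow{\pi'}A,\qquad \Sigma^{-1}A\xrightarrow{\varphi}B\xrightarrow{\iota}C\xrightarrow{\pi}A,$$
and a morphism $h\colon C'\to C$ with $hj=\iota g_2$ and $\pi h=\pi'$.

Each $G\in\mathcal G$ turns both triangles into short exact sequences. Since $G(h)G(j)=0$, the map $G(h)$ descends to a section $G(A)\to G(C)$ of $G(\pi)$. These sections commute with all natural transformations, because $G(h)$ does and $G(\pi')$ is surjective. Hence $\mathcal G(C)\cong\mathcal G(A\oplus B)$.

On the other hand, consider the exact sequence of finite groups
$$[A,B]_*\to[A,C]_*\to[A,A]_* .$$
The second map misses the identity, because $\varphi\ne0$. Therefore $|[A,C]_*|<|[A,A\oplus B]_*|$.

Now take $k$ of the given primes $p_1,\dots,p_k$, and further distinct primes $q_x$ for $x\in X$. For $I\subseteq\{1,\dots,k\}$, use (F2) to choose a Kirchberg $X$-algebra equivalent to
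$$D_I=\bigoplus_{i\in I}C_{p_i}\oplus\bigoplus_{i\notin I}(A_{p_i}\oplus B_{p_i})\oplus\bigoplus_{x\in X}R_x/q_x .$$
These algebras have isomorphic invariants. There are no nonzero morphisms between objects annihilated by coprime integers. So the orders of the groups $[A_{p_i},D_I]_*$ determine $I$, and the $D_I$ are pairwise inequivalent in $KK(X)$.

Finally, the simple subquotient at $x$ is the only one with $q_x$-torsion in its $K$-theory. Any isomorphism between two of the algebras would therefore be an isomorphism over $X$. ∎

The next lemma shows that one rational phantom is enough.

**Lemma 5.2.** *Let $\mathcal G$ be finite. Let $\psi\colon A\to B$ be a morphism of infinite order between small objects, with $G(\psi)\otimes\mathbb Q=0$ for all $G\in\mathcal G$. Then the hypothesis of Lemma 5.1 holds for all large $p$, with $A_p=A/p$ and $B_p=B/p$.*

*Proof.* All groups involved are finitely generated. So for large $p$, the groups $G(A)$, $G(B)$ and $[A,B]_*$ have no $p$-torsion, and $\psi\notin p[A,B]$. Let $g_1\colon\Sigma^{-1}(A/p)\to A$ be the boundary morphism, and let $g_2$ be the composite $A\xrightarrow{\psi}B\to B/p$.

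The image of $G(g_1)$ is the kernel of $p$ on $G(A)$, which is zero. The image of $G(\psi)$ is finite of order prime to $p$, so it vanishes in $G(B)/p$. Thus $g_1$ and $g_2$ are phantoms.

If $g_2g_1=0$, then $g_2$ is divisible by $p$ in $[A,B/p]=[A,B]/p$. This forces $g_2=0$, contrary to $\psi\notin p[A,B]$. ∎

Rational phantoms come from pencils of modules. Fix a frame and finitely generated free groups $M_v$ in degree zero. Let $\rho_\alpha,\sigma_\alpha\colon M_w\to M_v$ be homomorphisms. For $\lambda\in\mathbb Z$, let $M^\lambda$ be the lattice with structure maps $\rho_\alpha+\lambda\sigma_\alpha$.

Then $a_{M^\lambda}=a+\lambda b$ for fixed morphisms $a,b\colon Z_1\to Z_0$. From the triangle
$$Z_1\xrightarrow{a+\lambda b}Z_0\xrightarrow{\iota}\widehat M^\lambda\xrightarrow{\pi}\Sigma Z_1$$
we obtain a morphism
$$\psi_\lambda=\Sigma(\iota b)\circ\pi\colon\widehat M^\lambda\to\Sigma\widehat M^\lambda .$$
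Let $\delta_\lambda$ be the map (3.1) for $M=M^\lambda$ and $B=\widehat M^\lambda$.

**Lemma 5.3.**

1. *The morphism $\psi_\lambda$ has infinite order if $\sigma$ is not in the image of $\delta_\lambda\otimes\mathbb Q$.*
2. *Let $G$ be a homological functor which is finitely generated on small objects. Then $G(\psi_\lambda)\otimes\mathbb Q=0$ for all but at most $\operatorname{rank}G(Z_1)$ values of $\lambda$.*

*Proof.* In the target of $\delta_\lambda$, the morphism $\iota b$ is the element $-\sigma$. The cokernel of $\delta_\lambda$ embeds in $[\widehat M^\lambda,\Sigma\widehat M^\lambda]$ by composition with $\pi$. This gives (1).

For (2), work over $\mathbb Q$ and put $L_\lambda=G(a)+\lambda G(b)$. A minor of $L_\lambda$ is a polynomial in $\lambda$ of degree at most $\operatorname{rank}G(Z_1)$. So the rank of $L_\lambda$ is maximal for all but that many $\lambda$.

At such a $\lambda$ we have $G(b)(\ker L_\lambda)\subseteq\operatorname{im}L_\lambda$. Indeed, suppose $\xi\in\ker L_\lambda$ violates this. For small $\varepsilon\neq0$, the vector $L_{\lambda+\varepsilon}\xi=\varepsilon G(b)\xi$ is then independent of the image under $L_{\lambda+\varepsilon}$ of a complement of $\ker L_\lambda$, and the rank increases.

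Since $G(\pi)$ has image $\ker L_\lambda$ and $G(\iota)$ annihilates $\operatorname{im}L_\lambda$, the claim follows. ∎

**Theorem 5.4.** *Suppose $X$ is not a Dynkin space. For every finite invariant there are arbitrarily many pairwise non-isomorphic Kirchberg $X$-algebras whose subquotients have finite $K$-groups and whose invariants are isomorphic.*

*Proof.* By Theorem 3.6 there is a frame whose Tits form is not positive definite. Taking absolute values, we find a nonzero vector $d\geq0$ with $\sum d_v^2\le\sum_{v\to w}d_vd_w$. Put $M_v=\mathbb Z^{d_v}$.

For every choice of structure maps $\rho$, the kernel of $\delta$ contains the identity. By comparing ranks, $\delta\otimes\mathbb Q$ is not surjective. Choose $\rho$ so that the rank $r$ of $\delta$ is as large as possible, and choose $\sigma$ outside the image of $\delta\otimes\mathbb Q$.

The image of $\delta_\lambda$ has rank at most $r$ for every $\lambda$. Together with $\sigma$ it spans a space of dimension $r+1$ at $\lambda=0$, and hence of dimension at least $r+1$ for all but finitely many $\lambda$. By Lemma 5.3, some $\psi_\lambda$ has infinite order and vanishes rationally under every member of the invariant. Now apply Lemmas 5.2 and 5.1. ∎

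This proves (3)⇒(1) in Theorem 1.1. The implication (2)⇒(3) is trivial, so the theorem is proved. The same method shows that the invariant of Section 4 is as short as possible.

**Proposition 5.5.** *Let $X$ be a Dynkin space. Let $T_1,\dots,T_m$ be small objects such that no ring $[T_i,T_i]\otimes\mathbb Q$ has a nontrivial idempotent. If $([T_i,-]_*)_i$ classifies Kirchberg $X$-algebras, then $m$ is at least the number of positive roots of $q_X$.*

*Proof.* Let $E$ be a root. Choose a finite sum $T_0$ of copies of the $T_i$ and $\Sigma T_i$, and a morphism $T_0\to E$ which is surjective on each $[T_i,-]_*$. The morphism from $E$ to its cone is a phantom. By Lemmas 5.2 and 5.1 it has finite order, so a nonzero multiple of $\mathrm{id}_E$ factors through $T_0$.

Since $[E,E]=\mathbb Z$, the object $E$ is rationally a retract of some $T_i$ or $\Sigma T_i$. By the hypothesis on idempotents it is rationally isomorphic to that object. So the class of $E$ in the Grothendieck group is $\pm$ the class of $T_i$. Different positive roots give classes which differ even up to sign. ∎

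## 6. Applications to real rank zero and to coefficients

Let $X_{\mathrm{rr}}$ be the space with ten points $t$, $t_1,\dots,t_4$, $s_1,\dots,s_4$, $o$, whose order is generated by
$$t<t_i<s_j<o\qquad(i\ne j).$$

**Theorem 6.1.** *No finite invariant classifies the Kirchberg $X_{\mathrm{rr}}$-algebras of real rank zero. In particular, filtered $K$-theory does not.*

*Proof.* Let $\mathcal G$ be a finite invariant. We may enlarge it to contain filtered $K$-theory. The objects $R_t,R_{t_1},\dots,R_{t_4}$ form a frame with arrows $t\to t_i$. Let $M^\lambda$ be the lattice with $V=\mathbb Z^2$ at $t$, with $\mathbb Z$ at each $t_i$, and with structure maps given by the vectors
$$e_1=(1,0),\qquad e_2=(0,1),\qquad e_3=(1,1),\qquad e_4=(1,\lambda).$$

An endomorphism of $\mathbb Q^2$ which preserves the first three lines is scalar. So an element in the image of $\delta_\lambda\otimes\mathbb Q$ whose first three components vanish has its fourth component in $\mathbb Qe_4$. Since $\sigma=(0,0,0,(0,1))$, Lemma 5.3 shows that every $\psi_\lambda$ has infinite order. Fix $\lambda$ so that $\psi_\lambda$ vanishes rationally under $\mathcal G$, and put $A=\widehat M^\lambda$.

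Let $V_i=\mathbb Ze_i$, and let $\Omega\cong\mathbb Z^2$ be the cokernel of the injection $V\to\bigoplus_jV/V_j$. Let $B$ be the cone of the resulting morphism
$$\bigoplus_jR_{s_j}\otimes(V/V_j)\longrightarrow R_o\otimes\Omega .$$
Applying $[R_t,-]_*$ to this morphism gives a surjection with kernel $V$. Applying $[R_{t_i},-]_*$ gives $\bigoplus_{j\ne i}V/V_j\to\Omega$, which is a surjection with kernel $V_i$.

Thus $H(B)$ is $M^\lambda$ placed in odd degree. By (3.2) there is a morphism $g\colon\Sigma A\to B$ which is bijective on $H$, and hence on $[A,-]_*$. So $g\psi_\lambda\colon A\to B$ has infinite order and vanishes rationally under $\mathcal G$.

Lemmas 5.2 and 5.1 now give non-isomorphic Kirchberg $X_{\mathrm{rr}}$-algebras with the invariant of a direct sum of objects $A/p$, $B/p$ and $R_x/q$. It remains to check that these algebras have real rank zero.

Each of these summands is the cone $C$ of a morphism $L\to L'$ between finite sums of objects $R_x/n$. All subquotients of $L$ and $L'$ have zero $K_1$. For open sets $U'\subseteq U$, the maps
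$$K_0(L'(U))\to K_0(L'(U\setminus U'))\to K_0(C(U\setminus U'))$$
are therefore surjective. Hence $K_0(C(U))\to K_0(C(U\setminus U'))$ is surjective.

This property is visible in filtered $K$-theory, so our algebras have it too. By [PR, Theorem 4.2], it is equivalent to real rank zero for separable purely infinite $C^*$-algebras with finitely many ideals. ∎

For an invariant $\mathcal G$, let $\underline{\mathcal G}$ be the infinite invariant consisting of the functors $G$ and $G(-\otimes\mathcal O_{n+1})$, for $G\in\mathcal G$ and $n\ge2$. Its natural transformations include all Bockstein operations. Let $S$ be the pseudocircle.

**Theorem 6.2.** *There is no finite invariant $\mathcal G$ over $S\times S$ for which $\underline{\mathcal G}$ classifies the Kirchberg $(S\times S)$-algebras whose subquotients have finite $K$-groups.*

*Proof.* The four objects $R_x$ over $S$ form a frame with four arrows. Let $M^\lambda$ have $\mathbb Z$ at each vertex and structure maps $1,1,1,\lambda$. If $\delta_\lambda(f)$ vanishes on the first three arrows, then $f$ is constant and $\delta_\lambda(f)=0$. By Lemma 5.3, every $\psi_\lambda$ has infinite order. Put
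$$N=\widehat M^\lambda\otimes\widehat M^\mu,\qquad\psi'=\psi_\lambda\otimes1,\qquad\psi''=1\otimes\psi_\mu .$$

The exterior product identifies $R_x\otimes R_y$ with $R_{(x,y)}$, and it is bijective on the morphism groups between these generators. By the five lemma it is rationally bijective for all small objects. So the composite of $\psi'$ and $\psi''$, which is $\pm\psi_\lambda\otimes\psi_\mu$, has infinite order.

Let $G$ be the direct sum of the members of $\mathcal G$. Since $\widehat M^\mu$ is a cone of a morphism between two fixed objects, the ranks of $G(Z_1\otimes\widehat M^\mu)$ and $G(\widehat M^\lambda\otimes Z_1)$ have a bound $r$ independent of $\lambda$ and $\mu$. By Lemma 5.3, for each $\mu$ there are at most $r$ values of $\lambda$ with $G(\psi')\otimes\mathbb Q\ne0$. The symmetric statement holds for $\psi''$. A square grid of side $2r+1$ therefore contains a pair $(\lambda,\mu)$ for which both maps vanish rationally. Fix such a pair.

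For large $p$ we have $G(N/p)=G(N)/p$, so $G$ annihilates $\psi'\otimes\mathcal O_{p+1}$ and $\psi''\otimes\mathcal O_{p+1}$. By the Künneth theorem, $\mathcal O_{p+1}\otimes\mathcal O_{n+1}$ is $KK$-equivalent to $0$ or to $\mathcal O_{p+1}\oplus\Sigma\mathcal O_{p+1}$. Hence both morphisms are $\underline{\mathcal G}$-phantoms.

Their product is nonzero for large $p$. Indeed, its composite with $N\to N/p$ is the reduction modulo $p$ of an element of infinite order in a finitely generated group. Lemma 5.1 now applies to $\underline{\mathcal G}$. ∎

## 7. Examples

### 7.1. Case I: trees and four-point spaces

If the Hasse diagram of $X$ is a tree, the $R_x$ already form a frame. A finite classifying invariant then exists exactly when the tree has type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$, whatever its orientation. The invariant has
$$\tfrac12n(n+1),\qquad n(n-1),\qquad 36,\qquad 63,\qquad 120$$
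graded groups, respectively. No finite invariant classifies the algebras with a least nonzero ideal, a quotient which is a sum of four simple algebras, and otherwise arbitrary Kirchberg subquotients.

There are ten connected $T_0$ spaces with four points. Computing $q_X$ shows that four have type $A_4$, five have type $D_4$, and the remaining one is the pseudocircle. So the pseudocircle is the only space with at most four points over which no finite invariant is complete.

The space $a_1,a_2,a_3<b$ underlies the mixed examples in [ERR, Section 7.2], where the lifting to $KK(X)$ is obtained from real rank zero. With the twelve groups of type $D_4$, Corollary 4.3 needs no assumption on the real rank.

### 7.2. Case II: products

Let $X_n$ be the linearly ordered space with $n$ points. The form of $X_2\times X_n$ has type $D_4$, $E_6$ and $E_8$ for $n=2,3,4$, and is not positive definite for $n\ge5$. Thus Kirchberg $(X_2\times X_4)$-algebras are classified by $120$ graded groups and their natural transformations. Over $X_2\times X_5$, no finite invariant suffices.
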